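# Stable Sets with Few Disjoint Odd Cycles: Polynomial-Size Extended Formulations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given a graph with at most $k$ vertex-disjoint odd cycles, we ask whether its **stable set polytope** is the projection of a polyhedron with polynomially many inequalities. This was known for $k\le 1$, and for graphs of bounded genus. We prove it for every fixed $k$, by a reduction to walks in a homology cover of a dual graph. We also obtain polynomial-size formulations for graphs of bounded odd-cycle-packing-treewidth, and for 0/1 programs with bounded subdeterminants and two nonzeros per row.

## 1 Introduction

Given a graph $G$ on $n$ vertices, a **stable set** is a set of pairwise non-adjacent vertices, which we identify with its 0/1 vector. The convex hull of these vectors is $\mathrm{STAB}(G)$. An **extended formulation** of a polytope $P$ is a linear system whose solution set projects onto $P$. The **extension complexity** $\mathrm{xc}(P)$ is the least number of inequalities in such a system. The **odd cycle packing number** $\mathrm{ocp}(G)$ is the largest number of vertex-disjoint odd cycles in $G$. We study the following question:

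> For fixed $k$, does $\mathrm{ocp}(G)\le k$ imply that $\mathrm{xc}(\mathrm{STAB}(G))$ is polynomial in $n$?

As a toy application, suppose you host a dinner every week, and some pairs of your friends cannot be invited together. How much you want to see each friend changes weekly, and you would like a single linear program that always finds the best guest list. If every feud runs between two families, one inequality per feud is enough. Odd cycles of feuds break this program, and we ask whether it can be repaired when few of them are disjoint.

A fast algorithm does not answer the question. Matchings can be optimized in polynomial time, but their polytope has exponential extension complexity [20]. Bimodular integer programs can also be solved in polynomial time [1], and their integer hulls can have superpolynomial extension complexity [2].

We consider three settings:

- **Bounded odd cycle packing number**, as above.
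- **Bounded OCP-treewidth** [4], where the graph is glued in a tree-like way from pieces of bounded odd cycle packing number.
- **Totally $\Delta$-modular 0/1 programs with two nonzeros per row**, where every square submatrix of the integer constraint matrix has determinant at most $\Delta$ in absolute value.

Part of our method resembles the work of Spalding-Jamieson and Naredla [21] on separating two points by obstacles. They replace a global topological condition by crossing counts with a fixed path. They store the count in a "homology cover", and this leaves a shortest-path problem. We use a similar cover for the edges that a stable set fails to touch.

### 1.1 Prior Work (Brief)

We give only the closest results here, and a longer account in Appendix A.

Conforti, Fiorini, Huynh and Weltge [6] gave a formulation of size $O(n^2)$ for $\mathrm{ocp}(G)\le1$. Conforti, Fiorini, Huynh, Joret and Weltge [5] gave a polynomial one when both $\mathrm{ocp}(G)$ and the genus are bounded. Fiorini, Joret, Weltge and Yuditsky [7] then found a polynomial-time *algorithm* for every fixed $k$, and our proof follows its outline. To our knowledge, the polyhedral question has remained open for every $k\ge2$.

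### 1.2 Results and Organization

We answer the question positively for every $k$. Table 1 lists the results.

| Setting | Known algorithm | Old size | New size |
|---|---|---|---|
| $\mathrm{ocp}\le k$ | polynomial [7] | $O(n^2)$ for $k\le1$ [6]; polynomial for bounded genus [5] | $n^{f(k)}$ (Thm. 7) |
| OCP-treewidth $\le k$ | polynomial [4] | none in general | $n^{f(k)}$ (Thm. 8) |
| 0/1, totally $\Delta$-modular, two nonzeros per row | polynomial [7] | none in general | $n^{f(\Delta)}$ (Cor. 9) |

*Table 1: Sizes of extended formulations, for $n\ge2$ vertices or variables. The function $f$ differs between rows.*

Section 2 explains the cover informally, and Appendix B treats it rigorously. Section 3 derives the results. Two supporting lemmas are proved in Appendices C and D.

## 2 Homology and Stable Sets [Informal]

This section gives the picture behind the proof. Nothing later depends on it.

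For a vector $x$ on the vertices, the **slack** of an edge $uv$ is $y_{uv}=1-x_u-x_v$. If $x$ is a stable set, an edge with slack $1$ is **loose**. After some preprocessing of the weights, finding a heavy stable set amounts to making the loose edges cheap.

Start with a plane graph that has exactly two odd faces, $s$ and $t$. A cycle is odd exactly when it separates $s$ from $t$. Fix a curve $\pi$ from $s$ to $t$. Away from $\pi$ the vertices can be properly coloured black and white, and the two colours trade places across $\pi$.

In a region without loose edges, a stable set takes all the black vertices or all the white ones. The loose edges form the borders between such regions, and one border must run from $s$ to $t$. A border always has the same colour on its left, except that the colours are exchanged whenever it crosses $\pi$. It must therefore remember the parity of its crossings with $\pi$.

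The cover of [21] stores exactly this bit. Take two copies of the dual graph. Direct one with black on the left and the other with black on the right, and connect them crosswise along $\pi$. The cheapest border is then a shortest path.

For general graphs we extend this picture in three ways:

- **The bit is defined locally.** A border enters and leaves an even face at positions of opposite parity. Using two copies of each face, one per parity, works on every surface.
- **Handles and crosscaps add counters.** On a surface of Euler genus $g$, a set of borders is valid when its signed crossing numbers with $g$ fixed closed walks are right.
- **The rest of the graph goes into one hole.** Borders may end on the hole. Since they do not cross, their ends can be assembled using boundedly many intervals of the hole at a time.

To get a single linear program, we must also ensure that the way a stable set is taken apart never depends on the weights.

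## 3 Polyhedral Results

### 3.1 Certificates

A **problem** is a finite non-empty set of solutions with a family of real objective functions. The **gap** of an objective $W$ is the function $\max W-W$. A **certificate** is a list of non-negative functions on the solutions such that every gap is a non-negative linear combination of them. We write $\mathrm{cs}$ for the least length of a certificate. In particular, $\mathrm{cs}(G)$ refers to the stable sets of $G$ with all linear objectives.

The following is one direction of Yannakakis's theorem [22].

**Lemma 1.** $\mathrm{xc}(\mathrm{STAB}(G))\le \mathrm{cs}(G)$.

*Proof.* Let $F=(F_1,\dots,F_p)$ be a certificate, and let $L$ be the affine hull of the points $(x,F(x))$ for stable sets $x$. Put $Q=\{(x,u)\in L:u\ge0\}$. The projection of $Q$ contains $\mathrm{STAB}(G)$.

For each weight vector $w$, with optimum $\alpha$, there is $\lambda\ge0$ with $\alpha-w\cdot x=\lambda\cdot F(x)$ on all stable sets. So $\alpha-w\cdot x=\lambda\cdot u$ holds on $L$, and $w\cdot x\le\alpha$ holds on $Q$. Hence the projection is exactly $\mathrm{STAB}(G)$. ∎

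**Observation 2.**

1. *Sums.* Fix maps $\varphi_i$ from the solutions of a problem to those of problems $\Pi_i$. If every gap has the form $\sum_i\gamma_i\circ\varphi_i$, with $\gamma_i$ a gap of $\Pi_i$, then $\mathrm{cs}\le\sum_i\mathrm{cs}(\Pi_i)$.
2. *Cases.* If the solutions are partitioned into non-empty classes $\Pi_i$, then $\mathrm{cs}\le\sum_i(1+\mathrm{cs}(\Pi_i))$.
3. $\mathrm{cs}(G)$ is at most the sum of $\mathrm{cs}$ over the components of $G$. Also, $\mathrm{cs}(G)\le2^{|Z|}(1+\mathrm{cs}(G-Z))$ for all $Z\subseteq V(G)$.
4. If $G$ is bipartite, then $\mathrm{cs}(G)\le n^2+2n$.

*Proof.* For (1), compose the certificates with the maps. For (2), use the indicator of each class, and the certificate of each class extended by zero.

The first part of (3) follows from (1). For the second, split into cases by $x\cap Z$. Within a case, give weight zero to the neighbours of $x\cap Z$. The gap of the case is then a gap of $G-Z$.

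For (4), $\mathrm{STAB}(G)$ is described by $0\le x_v\le1$ and $x_u+x_v\le1$ for the edges $uv$. By LP duality, the slacks of these inequalities form a certificate. ∎

We also need the known link between dynamic programs and linear programs [16]. A **dynamic program** has finitely many types, some of them final, and finitely many rules. Each rule builds a type from at most two types. A **derivation** is a tree of rule applications, and we require that there are finitely many derivations. Each objective assigns a gain to every rule, and the value of a derivation is its total gain.

**Lemma 3.** *Suppose that for every objective $W$, each derivation of a final type has value at most $\max W$. Suppose also that every solution $x$ has a derivation of a final type, independent of $W$, with value $W(x)$. Then $\mathrm{cs}$ is at most the number of rules plus the number of types.*

*Proof.* Discard the types with no derivation, and the rules that use them. Let $p(\tau)$ be the best value of a derivation of $\tau$. For a rule $r$ that builds $\tau$, let $\lambda_r$ be $p(\tau)$ minus the gain of $r$ and minus the $p$-values of its inputs. Then $\lambda_r\ge0$.

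Suppose the derivation of $x$ ends in $\tau_x$ and uses rule $r$ exactly $N_r(x)$ times. Telescoping gives
$$\max W-W(x)=\bigl(\max W-p(\tau_x)\bigr)+\sum_r\lambda_rN_r(x).$$
So the functions $N_r$ and the indicators of $\tau_x=\tau$, for final $\tau$, form a certificate. ∎

### 3.2 Graphs with One Hole

A **one-hole problem** is given by a connected graph $(V,E)$, cellularly embedded in a surface of Euler genus $g$, with the following data:

- One face, the **hole**, is bounded by a cycle $b_1,\dots,b_m$. Every other face has even length. Vertices off the hole are **inner**.
- Each $b_j$ has at most $D$ **states**, and each state has a **label** in $\{0,1\}$.
- Each hole edge $b_jb_{j+1}$ (indices modulo $m$) has a set of **allowed** pairs of states. No allowed pair has both labels $1$.

A solution is a stable set $x$ together with states $s_j$, such that consecutive states are allowed and $s_j$ has label $x_{b_j}$. The objectives are all functions
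$$\sum_{v\text{ inner}}w_vx_v+\sum_j\omega_j(s_j,s_{j+1})$$
with real $w$ and $\omega_j$.

**Theorem 4.** *Every one-hole problem has $\mathrm{cs}\le(D|E|)^{O(g+1)}$.*

This is where the cover is used. The proof is in Appendix B.

### 3.3 Bounded Odd Cycle Packing Number

A **near-embedding of order $h$** writes a graph as a union of edge-disjoint subgraphs $A$, each with a boundary $\partial A\subseteq V(A)$, as follows:

- Two subgraphs share only vertices that lie in both boundaries.
- Each $A$ has a closed disc in a fixed surface of Euler genus at most $h$, with $\partial A$ drawn on its rim. Two discs meet only at common boundary vertices.
- Subgraphs with $|\partial A|\le3$ are **cells**, and the others are **vortices**. There are at most $h$ vortices, and their discs are disjoint.
- A vortex with boundary $v_1,\dots,v_p$, in cyclic order, has **bags** $X_1,\dots,X_p$ covering its vertices and edges. Here $v_i\in X_i$, the bags containing any vertex are consecutive, and $|X_i\cap X_{i+1}|\le h$.

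It is **bipartite** if every cell and every bag induces a bipartite graph.

**Lemma 5.** *For every $k\ge1$ there is $h$ with the following property. If $\mathrm{ocp}(G)\le k$, then for some set $Z$ of at most $h$ vertices, either every component of $G-Z$ has $\mathrm{ocp}\le k-1$, or $G-Z$ has a bipartite near-embedding of order $h$.*

**Lemma 6.** *Fix $h$ and $k$. If $\mathrm{ocp}(G)\le k$ and $G$ has a bipartite near-embedding of order $h$, then $\mathrm{cs}(G)$ is polynomial in $n$.*

Lemma 5 is a weak form of the structure theorem of [7], and we derive it in Appendix C. Lemma 6 is a reduction to Theorem 4, given in Appendix D. Together they give the main result.

**Theorem 7.** *For every $k$ there is $f(k)$ such that every graph with $n\ge2$ vertices and $\mathrm{ocp}(G)\le k$ satisfies $\mathrm{xc}(\mathrm{STAB}(G))\le\mathrm{cs}(G)\le n^{f(k)}$.*

*Proof.* We use induction on $k$. The case $k=0$ is Observation 2(4). For $k\ge1$, take $Z$ from Lemma 5. By Observation 2(3) it suffices to bound $\mathrm{cs}(G-Z)$. In the first outcome, apply the induction hypothesis to each of the at most $n$ components. In the second, apply Lemma 6. Lemma 1 gives the bound on $\mathrm{xc}$. ∎

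### 3.4 Bounded OCP-Treewidth

Following [4], $G$ has **OCP-treewidth** at most $k$ if it has a tree decomposition with bags $B_t$ and sets $A_t\subseteq B_t$ such that:

- adjacent bags share at most $k$ vertices;
- $|A_t|+\mathrm{ocp}(G[B_t\setminus A_t])\le k$;
- every path of $G-A_t$ with both ends in $B_t$ stays in $B_t$.

**Theorem 8.** *For fixed $k$, graphs of OCP-treewidth at most $k$ have stable set polytopes of polynomial extension complexity.*

*Proof.* Root the tree. Let $S_t$ be the intersection of $B_t$ with its parent bag, empty at the root. Let $U_t$ be the set of vertices outside $S_t$ that occur at or below $t$. For $a\subseteq S_t$, let $T_t(a)$ be the largest weight of a stable subset of $U_t$ with no neighbour in $a$. The gap at $x$ telescopes as
$$\sum_t\Bigl[T_t(x\cap S_t)-w\bigl(x\cap(B_t\setminus S_t)\bigr)-\sum_{c\text{ child of }t}T_c(x\cap S_c)\Bigr].$$
The terms with $B_t=S_t$ vanish, so at most $n$ terms remain.

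For each of these, split into at most $4^k$ cases by $x\cap(A_t\cup S_t)$. Every component of $G[U_c]$ has at most one neighbour in $B_t\setminus A_t$. So within a case, each $T_c$ is an affine function of the remaining coordinates. The term is therefore a non-negative constant plus a gap of a fixed induced subgraph of $G[B_t\setminus A_t]$. Theorem 7 and Lemma 1 finish the proof. ∎

### 3.5 Programs with Two Nonzeros per Row

**Corollary 9.** *Fix $\Delta$. If $A$ is totally $\Delta$-modular with at most two nonzeros per row, then for every $b$, the polytope $P=\mathrm{conv}\{x\in\{0,1\}^n:Ax\le b\}$ has extension complexity polynomial in $n$.*

*Proof.* Assume $P\neq\emptyset$. On 0/1 points, each row is redundant, or fixes variables, or forbids only the assignment of its two variables $u,v$ that maximizes it. Keep one row for each forbidden assignment. Build a graph $G$ on the variables, with one connection per kept row and new vertices $p,q$ each time:

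- For $x_u+x_v\le1$, add the edge $uv$.
- For $x_u\le x_v$, add a path $u,p,v$ and require $x_p+x_v=1$.
- For $x_u+x_v\ge1$, add a path $u,p,q,v$ and require $x_u+x_p=x_q+x_v=1$.

These requirements and the fixed variables define a face of $\mathrm{STAB}(G)$ that projects onto $P$. The graph has $O(n^2)$ vertices.

A connection has odd length exactly when the two entries of its row have equal signs. A cycle of $G$ gives a square submatrix whose rows have entries $a_i,a_i'$ in cyclic order, with determinant $\prod a_i-\prod(-a_i')$. For an odd cycle the two products have opposite signs, so the determinant has absolute value at least $2$. Disjoint cycles give a block-diagonal submatrix. Hence $\mathrm{ocp}(G)\le\log_2\Delta$, and Theorem 7 applies. ∎

## 4 Conclusion

Bounded odd cycle packing number suffices for a polynomial-size extended formulation. Our result is an existence theorem: we have not analysed the time needed to write the formulation down, and the exponent depends on constants from graph minor theory. We leave three questions:

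- Can the size be reduced to $f(k)\,n^{O(1)}$? By [12], such an $f$ must be at least $2^{\Omega(k/\log k)}$.
- Does Corollary 9 extend from 0/1 variables to general integer variables?
- Is there a small explicit exponent for $k=2$?

## A Prior Work

### A.1 Stable Set Polytopes

In general, stable set polytopes have superpolynomial extension complexity [9], and it can be as large as $2^{\Omega(n/\log n)}$ [12]. The plane case with two odd faces, which we used as an illustration, was solved by Gerards [11]. Fiorini, Kober and McFarland [8] study the optimization problem on embedded graphs with few odd faces. We claim no priority for algorithms in that setting.

### A.2 Bounded Odd Cycle Packing Number

Several of our steps come from this line of work:

- Moving weights onto edges, viewing slack as a dual circulation in a homology class, and using a cover graph to get an extended formulation are from [5].
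- Replacing bipartite cells by small planar gadgets is from [6, 7].
- The dichotomy in Lemma 5, and a dynamic program over curves that end on vortices, are from [7].

The arguments of [5, 7] first arrange that the dual graph has an alternating orientation. We use two copies of each face instead, so two-sided odd cycles need no special treatment.

Our main addition is to make the whole chain of reductions yield one certificate for all weights. The preprocessing and the gadgets depend on the weights. Equation (1) and Lemma 16 confine this dependence to the coefficients of a fixed list of functions.

### A.3 Homology Covers

The two-sheeted cover is the main tool of [21]. That paper traces it to work on minimum cuts in surface graphs [3] and on obstacles in the plane [14]. A closely related odd-cycle formulation of point separation appears in [15].

## B Homology and Stable Sets

Here we prove Theorem 4. By Observation 2(2), we may fix the state of $b_1$, at the cost of a factor $O(D)$. Let $\lambda$ be its label.

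### B.1 Moving the Weights to the Edges

This step is a version of the Nemhauser–Trotter reduction [17], as used in [5]. Write $c(\delta(v))$ for the sum of $c$ over the edges at $v$.

**Lemma 10.** *Let $w\ge0$ be weights on the inner vertices. There is $c\in\mathbb R^E_{\ge0}$, zero on edges with no inner end, with the following properties. First, $w'_v:=c(\delta(v))\le w_v$ for all inner $v$. Second, every stable set can be changed at inner vertices, without losing $w'$-weight, so that it contains every $v$ with $w'_v<w_v$.*

*Proof.* Among the vectors $c\ge0$ that vanish on edges with no inner end and have the first property, choose one maximizing $\sum_{v\text{ inner}}w'_v$. Call $v$ deficient if $w'_v<w_v$.

Consider walks from a deficient vertex whose second, fourth, … edges have $c>0$. Adding $\varepsilon$ and $-\varepsilon$ alternately along such a walk changes $c(\delta(\cdot))$ only at its ends. By maximality, no such walk reaches the hole, and none of odd length ends at a deficient vertex.

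Let $I$ and $O$ be the sets of ends of the even and odd walks, respectively. They are disjoint. Otherwise an odd walk followed by a reversed even walk would be an odd walk ending at a deficient vertex. Every edge at $I$ goes to $O$, and every edge at $O$ with $c>0$ goes to $I$.

So a stable set $x$ has $w'$-weight at most $w'(I)$ inside $I\cup O$. The set $(x\setminus O)\cup I$ is stable and has the required properties. ∎

Now take any objective $W$, and split its inner weights as $w=w^+-w^-$ with $w^\pm\ge0$ of disjoint supports. Replacing $w$ by $w^+$ does not change the optimum, since inner vertices can be dropped from a solution. Apply Lemma 10 to $w^+$, and let $W'$ be the objective with inner weights $w'$. Then $\max W=\max W'+\sum_v(w_v^+-w'_v)$, and so
$$\max W-W=(\max W'-W')+\sum_vw^-_vx_v+\sum_v(w^+_v-w'_v)(1-x_v).\tag{1}$$

Moreover,
$$\sum_{v\text{ inner}}w'_vx_v=\sum_ec_e(1-y_e)-\sum_jc(\delta(b_j))x_{b_j}.$$
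The last sum can be absorbed into the $\omega_j$. So, at the cost of the $2|V|$ functions $x_v$ and $1-x_v$, it suffices to treat objectives
$$\sum_j\omega_j(s_j,s_{j+1})-\sum_ec_ey_e,\qquad c\ge0,\quad c=0\text{ on hole edges}.\tag{2}$$

### B.2 Signatures

For a closed walk $R=(e_1,\dots,e_\ell)$ and $y\in\mathbb Z^E$, put $R(y)=\sum_i(-1)^{i-1}y_{e_i}$. Suppose $y$ is the slack of $x\in\mathbb Z^V$ and $R$ starts at $v$. The sum telescopes to
$$R(y)=0\quad(\ell\text{ even}),\qquad R(y)=1-2x_v\quad(\ell\text{ odd}).\tag{3}$$
The **face equations** say that $R(y)=0$ for the boundary $R$ of every face other than the hole.

Take a spanning tree $T$ containing all hole edges but one. Take a spanning tree $T^*$ of the dual graph that uses no edge of $T$. By Euler's formula, exactly $g$ edges lie in neither tree. For the $i$th of them, let $R_i$ be the closed walk that goes from $b_1$ along $T$, over this edge, and back along $T$.

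The **signature** of $y$ is $\sigma(y)=(R_1(y),\dots,R_g(y))$. It is linear in $y$, and we write $\sigma(e)$ for its value on the unit vector of $e$. Define $\sigma^*\in\mathbb Z^g$ by $\sigma^*_i=0$ if $R_i$ has even length, and $\sigma^*_i=1-2\lambda$ otherwise. By (3), the slack of every solution has signature $\sigma^*$.

**Lemma 11.** *Fix 0/1 labels on the hole, with label $\lambda$ at $b_1$. Suppose that $y\in\mathbb Z_{\ge0}^E$ equals their slack on the hole edges, satisfies the face equations, and has signature $\sigma^*$. Then some stable set has these labels and has slack at most $y$ on every edge.*

*Proof.* Put $x_{b_1}=\lambda$, and extend $x$ along $T$ to an integer vector whose slack $y'$ equals $y$ on $T$. Then $x$ agrees with the labels.

By (3), $y'$ has signature $\sigma^*$. Each $R_i$ uses only one edge outside $T$, and uses it once. So $y'=y$ on the $g$ leftover edges.

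Root $T^*$ at the hole. The parent edge of any other face appears once on its boundary, so the face equation determines its value from the other edges. Both $y$ and $y'$ satisfy the face equations. Working from the leaves gives $y'=y$ everywhere.

Finally, take $\{v:x_v\ge1\}$. This set is stable because $y\ge0$. Each of its loose edges $uv$ has $x_u,x_v\le0$, and hence $y_{uv}\ge1$. ∎

### B.3 The Cover

Every edge has two **sides**, each of which is a position on the boundary walk of a face. Number the positions around each face other than the hole. These faces are even, so parities of positions are consistent around them.

The **cover** is a directed graph with two nodes $(f,0)$ and $(f,1)$ for every such face $f$. Second coordinates are read modulo $2$.

- A non-hole edge $e$, with sides at position $i$ of $f$ and position $i'$ of $f'$, gives the arcs $(f,i+1)\to(f',i')$ and $(f',i'+1)\to(f,i)$. Both arcs **cross** $e$.
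- A hole edge $e$, whose other side is at position $i$ of $f$, has $\mathrm{start}(e)=(f,i)$ and $\mathrm{end}(e)=(f,i+1)$.

A **border** is either a non-empty closed walk in the cover, or a walk from $\mathrm{start}(e)$ to $\mathrm{end}(e')$ for distinct hole edges $e,e'$. In the second case it also crosses $e$ and $e'$, and we call it a **chord**. The **crossing vector** of a family of borders counts the crossings of each edge.

**Lemma 12.** *Every crossing vector satisfies the face equations. The slack of every stable set is the crossing vector of a family of borders that can be drawn as disjoint simple curves.*

*Proof.* A visit to $(f,i)$ enters through a side of parity $i$ and leaves through a side of parity $i+1$. These contributions cancel in the equation of $f$.

Now take a stable set and a face other than the hole. Between consecutive loose sides, the values of $x$ alternate, beginning and ending with $0$. So consecutive loose sides have positions of opposite parity. Since the face is even, it has an even number of loose sides.

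Pair the loose sides consecutively, using disjoint arcs inside the face. Joining these arcs across the loose non-hole edges gives the required curves. ∎

For a set $J$ of hole edges, its **intervals** are its maximal runs of cyclically consecutive edges.

**Lemma 13.** *Take the disjoint chords of a stable set. Partition the hole edges into the end pairs of these chords and singletons. These parts can be merged, two at a time, into one part, so that every intermediate part has at most $6g+2$ intervals.*

*Proof.* If there is no chord, add the edges in cyclic order. Otherwise, merge each singleton, in cyclic order, into the part containing the preceding edge.

We maintain a set of surviving chords, and a division of the hole into runs, one for each end of a surviving chord. Each current part is the union of the two runs of a surviving chord.

Contracting the hole turns the surviving chords into a one-vertex embedded graph. Its facial walks define a surface of Euler genus at most $g$. While at least two chords survive, apply the following steps when possible:

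- If a facial walk has length $1$, the two runs of its chord are adjacent. Merge their union into a neighbouring run, and delete the chord.
- If a facial walk has length $2$, it uses two different chords, since otherwise there would be only one chord. Their four runs are adjacent in pairs. Merge these pairs, and delete one of the two chords.

Every part formed so far has at most two intervals. Suppose we stop with $p\ge2$ chords. All facial walks then have length at least $3$, so Euler's formula gives $1-p+2p/3\ge2-g$. Thus $p\le3g+1$ in every case. Merge the remaining parts in any order. ∎

### B.4 The Dynamic Program

We use only signatures $a\in\mathbb Z^g$ with entries of absolute value at most $2|E|$, and lengths $0\le\ell\le|E|$. There are two kinds of types:

- A **walk type** $(\mu,\nu,a,\ell)$ records two nodes of the cover, a signature and a length.
- A **cluster type** $(J,s,a,\ell)$ records a set $J$ of hole edges with at most $6g+2$ intervals, a signature and a length. It also records states $s$ for the hole vertices incident with exactly one edge of $J$.

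The rules are as follows, whenever the result is a type. Unstated gains are zero.

1. Create $(\nu,\nu,0,0)$.
2. Extend $(\mu,\nu,a,\ell)$ along an arc $\nu\to\nu'$ crossing $e$, to get $(\mu,\nu',a+\sigma(e),\ell+1)$. The gain is $-c_e$.
3. Turn $(\nu,\nu,a,\ell)$ with $\ell\ge1$ into the cluster $(\emptyset,\emptyset,a,\ell)$.
4. Choose a hole edge $e$ and an allowed pair whose labels differ. Create the cluster on $\{e\}$ with signature and length zero. The gain is the $\omega$-value of the pair.
5. Take $(\mathrm{start}(e),\mathrm{end}(e'),a,\ell)$ for distinct hole edges $e,e'$. Choose allowed pairs for both, with all labels $0$ and agreeing at any shared vertex. Create the cluster on $\{e,e'\}$ with signature $a+\sigma(e)+\sigma(e')$ and length $\ell$. The gain is the sum of the two $\omega$-values.
6. Merge two clusters with disjoint edge sets whose states agree at shared vertices. Add their signatures and their lengths.

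A cluster is final if it contains every hole edge and has signature $\sigma^*$. Every derivable cluster has $|J|+\ell\ge1$, so there are finitely many derivations. There are $(D|E|)^{O(g+1)}$ types and rules.

*Proof of Theorem 4.* We check both hypotheses of Lemma 3 for the objectives (2).

A final derivation specifies consistent allowed states on the whole hole, and a family of borders with some crossing vector $y$. Its value is (2), evaluated at these states and this $y$. By Lemma 12 and the rules, $y$ meets the hypotheses of Lemma 11. That lemma gives a solution with the same states and slack at most $y$. As $c\ge0$, the value of the derivation is at most the optimum.

Conversely, take a solution and its borders from Lemma 12. Build them with rules 1–3 and 5, and use rule 4 for the hole edges that are not loose. Merge in the order given by Lemma 13, and then add the closed borders.

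Each edge is crossed at most once, and each $R_i$ has length at most $2|E|$. So all lengths and signatures stay in range. The derivation is final, it does not depend on the objective, and its value is (2). ∎

## C Structure of Graphs with Few Disjoint Odd Cycles

Here we prove Lemma 5. We first recall some terms.

A **separation** $(A,B)$ of $G$ is a pair of edge-disjoint subgraphs with union $G$. Its order is $|V(A\cap B)|$. A **tangle** of order $\theta$ contains one of $(A,B)$ and $(B,A)$ for every separation of order less than $\theta$. We call the first member the **small side**. No small side may contain every vertex, and no three may have union $G$.

A tangle **controls** a $K_t$ minor if no branch set lies in the small side of a separation of order less than $t$. A minor is **odd** if its branch trees can be properly 2-coloured so that the edges joining them are monochromatic.

We use two published results.

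**Theorem 14** (Robertson and Seymour [19, (3.1)], with vortices decomposed by [18, (8.1)]). *For every $t$ there are $h_0$ and $\theta>t$ with the following property. Suppose a tangle of order $\theta$ in $G$ controls no $K_t$ minor. Then for some set $Z$ of at most $h_0$ vertices, $G-Z$ has a near-embedding of order $h_0$ in which the vertex set of each cell, and each bag, lies in a small side of the tangle.*

**Theorem 15** (Geelen, Gerards, Reed, Seymour and Vetta [10]). *For every $\ell$ there is $t>8\ell$ with the following property. Given a $K_t$ minor of $G$, either $G$ has an odd $K_\ell$ minor, or for some set $X$ of fewer than $8\ell$ vertices, $G-X$ has a bipartite block meeting every branch set that avoids $X$.*

*Proof of Lemma 5.* Put $\ell=3k+3$. Take $t$ from Theorem 15, take $h_0$ and $\theta$ from Theorem 14, and let $h=\max(h_0,3\theta)$.

Suppose the first outcome fails. Then for every set $X$ of at most $3\theta$ vertices, some component $C_X$ of $G-X$ has $\mathrm{ocp}=k$. It is unique because $k\ge1$, and $X\subseteq X'$ implies $C_{X'}\subseteq C_X$.

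For each separation of order less than $\theta$, with separator $X$, declare the side avoiding $C_X$ to be small. Given three separations, let $X'$ be the union of their separators. Then $C_{X'}$ avoids all three small sides, so we have a tangle.

Every small side induces a bipartite graph. Indeed, an odd cycle there would be disjoint from $k$ disjoint odd cycles in $C_X$.

Suppose the tangle controls a $K_t$ minor. An odd $K_{3k+3}$ minor would give $k+1$ disjoint odd cycles, one for each of $k+1$ disjoint triples of branch sets. So Theorem 15 gives a set $X$ and a bipartite block $U$ of $G-X$.

The component $C_X$ contains an odd cycle $O$, which lies in a different block. Hence $G$ has a separation $(A,B)$ of order at most $8\ell$ with $X\subseteq V(A\cap B)$, $O\subseteq A$ and $U\subseteq B$. Since $A$ is not bipartite, $B$ is small. Some branch set avoids $V(A\cap B)$. It meets $U$, so it lies in $B$. This contradicts control.

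Theorem 14 therefore applies, and the near-embedding it gives is bipartite. ∎

## D Reduction to One Hole

Here we prove Lemma 6. For a graph $P$ with boundary $\partial P$, its **interior** is $V(P)\setminus\partial P$. Given weights $w$ and $a\subseteq\partial P$, let $t_P(a)$ be the largest weight of a stable subset of the interior with no neighbour in $a$.

### D.1 A Gadget for Cells

The algebra in the next lemma is that of Kolmogorov and Zabih [13]. What we need in addition is that the extension $\hat a$ does not depend on $w$.

**Lemma 16.** *Let $P$ be a 2-coloured bipartite graph whose boundary is a stable set of size two or three. There is a 2-coloured bipartite plane graph $P'$ of constant size, with $\partial P$ on its outer face in the same colours. There is also a stable set $\hat a$ of $P'$ for each $a\subseteq\partial P$, with $\hat a\cap\partial P=a$, such that the following holds.*

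*For every $w$ there are weights on $P'$ and a constant $\kappa$ such that, for all $a$, the set $\hat a$ has weight $t_P(a)+\kappa$, and no stable set meeting $\partial P$ in $a$ has larger weight.*

*Proof.* Write $z_v=x_v$ on black vertices and $z_v=1-x_v$ on white vertices. In these coordinates the stable sets of $P$ are closed under coordinatewise minimum and maximum. Hence $t_P$ is supermodular in $z$.

A **link** between $u$ and $v$ is a path of length $2$ if they have the same colour, and of length $3$ otherwise. Give its internal vertices weight $\beta\ge0$. An optimal choice is to take one internal vertex whenever possible, by a fixed rule. This earns $\beta(1-x_u)(1-x_v)$ for length $2$, and $\beta(1-x_ux_v)$ for length $3$. In both cases it earns $\beta z_uz_v$ plus an affine function.

For two boundary vertices, $t_P$ is affine plus $\beta z_1z_2$ with $\beta\ge0$, so a single link suffices.

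For three boundary vertices, write
$$t_P=\text{affine}+\sum_{i<j}\beta_{ij}z_iz_j+\gamma z_1z_2z_3 .$$
Supermodularity gives $\beta_{ij}\ge0$ and $\beta_{ij}+\gamma\ge0$. Let $P'$ have a new black vertex $0$ and links between all pairs of $0,1,2,3$, drawn as $K_4$ with $0$ inside. If $\gamma\ge0$, use
$$\gamma z_1z_2z_3=\max_{z_0\in\{0,1\}}\gamma z_0(z_1+z_2+z_3-2).$$
If $\gamma<0$, put $\bar z=1-z$ and use
$$\gamma z_1z_2z_3=\text{affine}+\gamma\sum_{i<j}z_iz_j+\max_{z_0\in\{0,1\}}|\gamma|\,\bar z_0(\bar z_1+\bar z_2+\bar z_3-2).$$

In either case every product of two variables has a non-negative total coefficient, so the links realize it. The affine terms become $\kappa$ and the weights of the vertices $0,1,2,3$.

In both formulas, the maximum is attained when $z_0$ is the majority of $z_1,z_2,z_3$. This choice, together with the fixed rule on links, defines $\hat a$. ∎

### D.2 Proof of Lemma 6

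**Removing the interiors.** We first divide the near-embedding into **pieces**. In each cell $A$, set aside the edges between boundary vertices, and draw them along the rim of its disc.

- If some component of $A-\partial A$ is adjacent to three boundary vertices, the remainder of $A$ is one piece.
- Otherwise each component, together with its at most two neighbours, is a piece. These pieces can be drawn side by side in the disc.

Each vortex bag $X_i$ is also a piece, with boundary
$$Y_i=\{v_i\}\cup(X_i\cap X_{i-1})\cup(X_i\cap X_{i+1}).$$
Missing bags count as empty. Thus $|Y_i|\le2h+1$.

The interiors of the pieces are disjoint, and each has outside neighbours only in its own boundary. Let $V^*$ be the set of vertices in no interior. For a stable subset $x^*$ of $V^*$, put
$$W^*(x^*)=w(x^*)+\sum_Pt_P(x^*\cap\partial P).$$
The maximum of $W^*$ is the optimum of $w$ on $G$. So the gap of $w$ at $x$ is the gap of $W^*$ at $x\cap V^*$, plus
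$$\sum_P\bigl(t_P(x\cap\partial P)-w(x\cap\text{interior of }P)\bigr).$$

At most $n$ of these terms are nonzero. Once $x\cap\partial P$ is fixed, the term for $P$ is a gap of a fixed bipartite graph. By Observation 2, polynomially many functions cover all these terms. It remains to treat $W^*$.

**Inserting gadgets.** Let $G_0$ consist of the boundary vertices of all cells and vortices, the edges set aside, and a gadget from Lemma 16 for each cell piece with two or three boundary vertices. It is drawn in the surface, outside the vortex discs. The remaining cell pieces contribute only affine terms. If $G_0$ is empty, then $W^*$ has only one solution and we are done.

Consider the problem of choosing a subset of $V(G_0)\cup\bigcup_iY_i$ that is stable in $G_0$ and in every $G[Y_i]$. Its objectives are the linear functions plus arbitrary functions of each $x\cap Y_i$.

Every edge of $G[V^*]$ lies in $G_0$ or in some $G[Y_i]$. So by Lemma 16, each gap of $W^*$ is a gap of this problem, evaluated through the fixed extensions $\hat a$. By Observation 2(1), it suffices to treat this problem.

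**Collecting the odd faces.** Put a new **centre** vertex in each vortex disc, joined to its boundary vertices in order. From now on, use the cellular embeddings of the components that are defined by the facial walks of this drawing. Their total Euler genus is at most $h$.

Choose a maximal family of vertex-disjoint odd facial walks that contain no vortex boundary vertex. We claim that it has at most $k$ members.

Faces inside a gadget are even, so these walks consist of edges of $G$ and outer links of gadgets. Each outer link can be replaced by a path of the same parity through the interior of its piece. Two disjoint walks never use the same gadget, because any two of its outer links share an end. We obtain disjoint odd closed walks in $G$, each containing an odd cycle. This proves the claim.

Turn each chosen face into a trivial vortex. That is, add a centre joined once to each of its vertices $v$, with the set $Y=\{v\}$ for each. In every component that still has no centre, add a trivial vortex on one vertex. The vortex boundaries are pairwise disjoint, and every odd face now contains a boundary vertex of some vortex.

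**Making one hole.** Merge the centres one at a time. To merge two, join them by a new edge, attached at each centre between its last and first boundary vertex, and contract this edge.

Joining different components leaves the total Euler genus unchanged. There are at most $h+k$ other merges, and each adds at most $2$. We end with a connected graph of Euler genus $g\le3h+2k$ and a single centre.

The boundary vertices $v_1,\dots,v_p$ around this centre are the earlier boundaries concatenated, some possibly reversed. Index the sets $Y_1,\dots,Y_p$ accordingly. The sets containing any given vertex are still consecutive. Every odd face still contains some $v_i$, because only faces at a centre have changed.

Remove a small disc around the star formed by the centre and $v_1,\dots,v_p$. Its rim will be the hole.

- Wherever an edge of $G_0$ at $v_i$ crosses the rim, place a **port** owned by $v_i$.
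- Place **dummy** vertices on the rim so that no two ports are consecutive and the rim is a cycle. Assign their owners so that each $v_i$ owns a non-empty run of the rim, in the order $v_1,\dots,v_p$.

Every face that contained some $v_i$ now contains a hole edge. If such a face is odd, subdivide one of its hole edges by another dummy, owned by the owner of either end. Now all faces other than the hole are even.

The states of a hole vertex owned by $v_i$ are the stable subsets of $Y_i$. At a port, the label says whether the state contains $v_i$. At a dummy, the label is $0$. Consecutive states must be equal if they have the same owner. Between the owners $v_i$ and $v_{i+1}$, for $i<p$, they must agree on $Y_i\cap Y_{i+1}$.

The solutions of this one-hole problem correspond bijectively to those of the previous problem. The weights on $\bigcup_iY_i$, and the functions of the sets $x\cap Y_i$, can be placed in the $\omega_j$. We have $D\le2^{2h+1}$, $g\le3h+2k$ and $|E|=O(n^2)$, so Theorem 4 gives a certificate of polynomial size. ∎
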